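\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}

\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ew}{\mathbf E}
\newcommand{\Pw}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\epsilon}
\newcommand{\mix}{\mathrm{mix}}

\title{Absence of phase separation, hydrodynamic limit and mixing time for run-and-tumble particles with contact forces in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two run-and-tumble particles (RTPs) on a ring spend a positive fraction of their time jammed. This is often read as the germ of motility-induced phase separation (MIPS), but the steady state is unknown beyond three particles. We study $N$ athermal hard-core RTPs that push each other at contact, with an arbitrary finite tumble mechanism, as $N\to\infty$ at fixed density and tumble rate. We prove that MIPS never occurs. In the steady state, the length occupied by $n$ consecutive particles fluctuates on the scale $n^{1/2+o(1)}$ uniformly in $N$, and the largest cluster is at most polylogarithmic in $N$. The mean contact force obeys an equation of state $\Pi(\rho)$, which is strictly increasing and of order $\min(\rho,\rho^{1/3})$. From any initial condition, the diffusively rescaled density converges to the solution of $\partial_t\rho=\partial_y^2\Pi(\rho)$. The mixing time, in Wasserstein distance per particle, is of order $N^2$. No formula for the invariant measure is needed. The proofs represent the contact forces as the value of a control problem for the simple random walk, and use a Sturm-type argument to turn concentration of the forces into an exact ordering of the gaps.
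\end{abstract}

\noindent{\bf Keywords:} run-and-tumble particles, jamming, motility-induced phase separation, hydrodynamic limit, mixing time.

\section{Introduction, models and main results}

\subsection{Introduction}

A run-and-tumble particle (RTP) travels at constant velocity and draws a new velocity at random times. When many such particles obstruct each other, they slow down where they are dense and accumulate where they are slow. This feedback can split a purely repulsive system into a dense and a dilute phase, which is known as motility-induced phase separation (MIPS)~\cite{CT15}. The dynamics is not reversible and there is no Gibbs formula for its steady state. It is therefore hard to decide from the microscopic rules whether MIPS takes place. This is so even in one dimension, since the equilibrium argument against phase coexistence does not apply.

Exact results on jamming RTPs concern very few particles. The steady state of a pair was computed on the lattice in~\cite{SEB16,SEB17}, and in continuous space for general tumbles in~\cite{HGM23}. Guillin, Hahn and Michel~\cite{GHM25} proved that the lattice pair converges to the continuous one and found its mixing time; see also~\cite{EGH25}. Their motivation was the time that MIPS needs to emerge. Three particles were then solved in~\cite{HGM25}. That paper asks whether a large system forms one macroscopic cluster, many small ones or a fractal structure. It also points out the lack of hydrodynamic limits for jamming without thermal noise.

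For many particles, simulations and approximate theories mostly find finite clusters \cite{SG14,DCR20,Dol20}, and an argument against a transition, based on a model with restricted tumbling, is given in~\cite{MRM23}. On the other hand, a condensed phase was reported in simulations of a lattice model whose clusters drift at the mean velocity of their members~\cite{BG21}. The exact hydrodynamic limits of~\cite{Eri21,KEBT18} let the activity vanish at the lattice scale, so that a symmetric dynamics enforces known local equilibria. The homogenization results of~\cite{CDS22,AD24} require Brownian noise and uniformly monotone forces. None of these tools applies to hard cores that tumble and collide on the same time scale.

In this work, we answer these questions for hard-core RTPs interacting through contact forces, at every density and for every finite tumble mechanism. To our knowledge, this is the first proof of the absence of MIPS, and the first hydrodynamic limit, for athermal hard-core RTPs with independent tumbles at a fixed rate. One modelling point must be made at the outset. From four particles on, the pair dynamics has two natural continuations: particles in contact may push each other, or merely block each other as on the lattice. We treat the first and not the second (see Remark~\ref{rem:rule}).

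Our main object is the time-integrated contact force. It solves a fixed-point problem of Harrison--Reiman type~\cite{HR81} and resembles the odometer of a sandpile, with its least action principle~\cite{FLP10}. We write it as the value of a control problem, which shows that it is concentrated and that the pressure is a convex function of the mean gap. The central step then uses Sturm's principle that a one-dimensional parabolic flow creates no new sign changes~\cite{Ang88}. We deduce that a small difference of density between two systems driven by the same tumbles soon becomes an exact ordering of their gaps. These differences are summable over dyadic time scales, as in large-scale regularity theory for homogenization~\cite{AL87}, and this yields estimates that are uniform in time and in $N$.

\subsection{Models and main results}

\subsubsection{Velocity process}

Let $Q$ be the generator of an irreducible Markov chain on a finite set $\mathcal S$. Let $v:\mathcal S\to[-1,1]$ be non-constant, with mean zero under the stationary law. We call $(Q,v)$ the \emph{tumble mechanism}. Any finite mechanism with non-constant velocity takes this form after a change of frame and units. The instantaneous and finite tumbles of~\cite{GHM25} are examples.

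Particle $i\in\{1,\dots,N\}$ carries an independent copy $\zeta_i$ of the chain and has self-propulsion $\sigma_i=v(\zeta_i)$. These are extended $N$-periodically to $i\in\Z$. Unless stated otherwise, the $\zeta_i$ are stationary.

\subsubsection{Many-particle process}

Let $N\ge2$ and $u>0$. The ring has length $\ell=Nu$, so the density is $1/u$. A \emph{configuration} is a non-decreasing sequence $(x_i)_{i\in\Z}$ with $x_{i+N}=x_i+\ell$, and its \emph{gaps} are $\eta_i=x_{i+1}-x_i$. A \emph{cluster} is a maximal set of particles joined by zero gaps, and $K_i$ is the size of the cluster of $i$. Rods of length $d$ are obtained by replacing $x_i$ with $x_i+id$.

\begin{definition}[Jamming process]\label{def:process}
The positions are Lipschitz in time and satisfy, for almost every $t$,
\begin{equation}\label{eq:model}
\dot x_i=\sigma_i+\lambda_{i-1}-\lambda_i,\qquad \eta_i\ge0,\qquad\lambda_i\ge0,\qquad\lambda_i\eta_i=0 .
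\end{equation}
The $N$-periodic sequence $(\lambda_i)$ is the sequence of \emph{contact forces}.
\end{definition}

This is the standard description of overdamped hard particles~\cite{MRSV11}. Between tumbles, it is the gradient flow of a linear function on a convex polyhedron. It therefore has a unique solution, whose right derivative $V=(V_i)$ is the Euclidean projection of $\sigma$ onto the cone $\{V_i\le V_{i+1}\text{ whenever }\eta_i=0\}$ \cite[Theorem 3.1]{Bre73}. At least one gap is open, so $V$ determines $\lambda$. Each block of particles joined by positive forces moves at the mean of its self-propulsions. Hence
\begin{equation}\label{eq:basic}
|V_i|\le1,\qquad \lambda_i\le 2K_i,\qquad \sum_{i=1}^NV_i=\sum_{i=1}^N\sigma_i,\qquad\sum_{i=1}^NV_i^2=\sum_{i=1}^NV_i\sigma_i .
\end{equation}
The pair $(\eta,\zeta)$ is a Markov process. It has a unique invariant measure $\pi_{N,u}$ (Proposition~\ref{prop:doeblin}).

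\begin{rem}\label{rem:rule}
For $N=2$ the gap is reflected in $[0,\ell]$, and we recover the continuous processes of~\cite{GHM25}. For $N=3$ and instantaneous tumbles, the gap process is that of~\cite{HGM25}. For $N\ge4$ the choice of rule matters. A cluster with self-propulsions $(+1,+1,-1)$ moves at speed $1/3$ under~\eqref{eq:model}, whereas it is at rest under the blocking rule of the lattice model~\cite{SG14}. Our proofs use the balance of action and reaction in~\eqref{eq:model}. The corresponding questions for the blocking rule are left open.
\end{rem}

\subsubsection{Main results}

\begin{thm}\label{thm:summary}
Fix a tumble mechanism and $u>0$.
\begin{enumerate}[label={\normalfont(\arabic*)}]
\item There is no phase separation. For every $\eps>0$ there are $C,c>0$ such that
\[
\pi_{N,u}\big(|x_n-x_0-nu|>n^{1/2+\eps}\big)\le Ce^{-n^c}\quad\text{for all }N\ge2,\ n\ge1,
\]
and the exponent $1/2$ cannot be lowered. With probability tending to one, no cluster and no gap exceeds a fixed power of $\log N$. As $N\to\infty$, $\pi_{N,u}$ converges locally to a spatially mixing measure.
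\item The stationary mean of $\lambda_0$ converges to a pressure $P(u)$. The function $P$ is convex, strictly decreasing and of order $\min(u^{-1},u^{-1/3})$.
\item If the rescaled initial empirical measure converges to any probability measure, then on the time scale $N^2$ the density converges to the unique solution of
\[
\partial_t\rho=\partial_y^2\,\Pi(\rho),\qquad \Pi(\rho)=P(1/\rho).
\]
\item The mixing time, in Wasserstein distance per particle, is of order $N^2$.
\end{enumerate}
\end{thm}

Point (1) is made precise in Theorem~\ref{thm:nomips}, Corollaries~\ref{cor:clusters} and~\ref{cor:limit} and Proposition~\ref{prop:optimal}. Points (2), (3) and (4) are Theorems~\ref{thm:eos}, \ref{thm:hydro} and~\ref{thm:mixing}. Point (1) concerns all scales, so it also excludes microphase separation on a diverging length scale and giant number fluctuations. Points (3) and (4) show that the time scale $N^2$ is the one on which an imposed macroscopic cluster \emph{dissolves}.

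Replacing $Q$ by $\omega Q$ replaces $P(u)$ by $P(\omega u)$, by a rescaling of space and time. The two regimes found for a pair in~\cite{GHM25} thus have many-body counterparts:
\begin{itemize}
\item in the \emph{diffusive} regime $\rho\ll\omega$, the pressure is of order $\rho/\omega$, as for an ideal gas;
\item in the \emph{persistent} regime $\rho\gg\omega$, the pressure is of order $(\rho/\omega)^{1/3}$, and the cluster of a given particle has mean size at least $c(\rho/\omega)^{2/3}$ (Proposition~\ref{prop:persistent}).
\end{itemize}
Clusters therefore become arbitrarily large as the persistence grows, but never macroscopic. The exponents have a heuristic reading. A cluster of $n$ particles carries forces of order $n^{1/2}$ and drifts at speed $n^{-1/2}$. It covers the distance $n/\rho$ to the next cluster within one tumble time when $n\lesssim(\rho/\omega)^{2/3}$.

\subsubsection{Plan of the paper}

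Section~\ref{sec:var} derives the control representation and the comparison principles. Section~\ref{sec:eos} constructs the pressure, and Section~\ref{sec:nomips} rules out phase separation. Section~\ref{sec:hydro} proves the hydrodynamic limit and Section~\ref{sec:mixing} determines the mixing time. Two estimates specific to the persistent regime are proved in the appendix.

\section{Variational formulation of the contact forces}\label{sec:var}

In the first two subsections the velocities are fixed and nothing is random. Write $\nabla f_i=f_{i+1}-f_i$ and $\Delta f_i=f_{i+1}-2f_i+f_{i-1}$. Set $Z_i(t)=\int_0^t\sigma_i$ and $\Lambda_i(t)=\int_0^t\lambda_i$, so that
\begin{equation}\label{eq:integrated}
x_i(t)=x_i(0)+Z_i(t)+\Lambda_{i-1}(t)-\Lambda_i(t),\qquad \eta_i(t)=\eta_i(0)+\nabla Z_i(t)-\Delta\Lambda_i(t).
\end{equation}
A superscript $w>0$, as in $\Lambda^w$ or $\eta^w$, refers to the solution started from the \emph{flat} configuration $x_i=iw$. It lives on the ring of length $Nw$ and is driven by the same velocities.

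\subsection{Control representation}

With $\xi_i(t)=-\frac12(\eta_i(0)+\nabla Z_i(t))$, the constraint $\eta_i\ge0$ reads
\begin{equation}\label{eq:constraint}
\Lambda_i\ge\xi_i+\tfrac12(\Lambda_{i-1}+\Lambda_{i+1}),
\end{equation}
with equality exactly when $\eta_i=0$. Since $\lambda_i\eta_i=0$ and $\eta_i$ is continuous, for $s>0$,
\begin{equation}\label{eq:increase}
\Lambda_i(s')<\Lambda_i(s)\text{ for all }s'<s\text{ close to }s\quad\Longrightarrow\quad\eta_i(s)=0 .
\end{equation}

\begin{definition}[Strategy]
Let $(S_k)$ be the simple random walk on $\Z$ started at $i$, with law $\Pw_i$ and expectation $\Ew_i$. A strategy with horizon $t$ consists of a bounded stopping time $\tau$ and of times $t\ge t_0\ge t_1\ge\dots\ge0$, where $t_k$ is a function of $S_0,\dots,S_k$. Its value is $\Ew_i\sum_{k<\tau}\xi_{S_k}(t_k)$.
\end{definition}

\begin{prop}[Control representation]\label{prop:control}
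$\Lambda_i(t)$ is the supremum of the values of all strategies started at $i$ with horizon $t$.
\end{prop}

\begin{proof}
Let $\Lambda^{(n)}_i(t)$ be the supremum over strategies with $\tau\le n$. Then $\Lambda^{(0)}=0$, and conditioning on the first step gives
\[
\Lambda_i^{(n+1)}(t)=\max\Big(0,\ \max_{s\le t}\big[\xi_i(s)+\tfrac12\big(\Lambda^{(n)}_{i-1}(s)+\Lambda^{(n)}_{i+1}(s)\big)\big]\Big).
\]
By~\eqref{eq:constraint} and induction, $\Lambda^{(n)}\le\Lambda$. The increasing limit $\Lambda^*\le\Lambda$ is periodic in $i$, is non-decreasing and lower semicontinuous in time, and satisfies~\eqref{eq:constraint}.

Suppose that the maximum of $\Lambda-\Lambda^*$ over $\Z\times[0,t]$ is positive. Let $s>0$ be the first time at which it is attained, say at $i$. As $\Lambda^*_i$ is non-decreasing, $\Lambda_i(s')<\Lambda_i(s)$ for $s'<s$, so $\eta_i(s)=0$. Thus $\Lambda$ satisfies~\eqref{eq:constraint} with equality at $(i,s)$, and $\Delta(\Lambda-\Lambda^*)_i(s)\ge0$. The maximum is then also attained at $(i\pm1,s)$. Repeating the argument shows that all gaps vanish at time $s$, which contradicts $\ell>0$.
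\end{proof}

Define $Y_k(s)$ by $Y_0=0$ and $Y_k-Y_{k-1}=\sigma_k(s)$. Let $\tau(s)$ be the first $k$ such that $k=\tau$ or $t_k\le s$. This is a stopping time and $\Delta Y=\nabla\sigma$. By Dynkin's formula, the value of a strategy started at $0$ equals
\begin{equation}\label{eq:value}
-\int_0^t\Ew_0\big[Y_{S_{\tau(s)}}(s)\big]\,ds-\frac12\,\Ew_0\sum_{k<\tau}\eta_{S_k}(0).
\end{equation}
For the flat start with spacing $u$, the last term is $-\frac u2\Ew_0\tau$. In particular, $\Lambda_0^u(t)$ is a convex non-increasing function of $u$.

\subsection{Comparison principles}

A \emph{potential} of the initial configuration is a sequence $U$ with $U_i-U_{i-1}=x_i(0)$. Translating all particles does not affect $\eta$ or $\Lambda$, so we are free to add any affine function of $i$ to $U$. For the flat start we may thus take $U_i^w=wi^2/2$. Set $W(t)=U-\Lambda(t)$. By~\eqref{eq:integrated},
\begin{equation}\label{eq:W}
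W_i-W_{i-1}=x_i-Z_i,\qquad \Delta W=\eta-\nabla Z .
\end{equation}
We say that a sequence $F$ has a \emph{dip} if $F_k<0<\min(F_j,F_l)$ for some $j<k<l$.

\begin{lem}[Comparison]\label{lem:comparison}
Consider two solutions with the same $N$ and the same velocities, on rings of possibly different lengths. Let $F=W-W'$, so that $\Delta F=\eta-\eta'$.
\begin{itemize}
\item[(i)] The maximum of $F$ over a box $\{a,\dots,b\}\times[t_0,t_1]$ is attained at a point with $t=t_0$ or $i\in\{a,b\}$.
\item[(ii)] If $F(t)$ has a dip, then so does $F(0)$.
\item[(iii)] If $\eta(0)\le\eta'(0)$, then $\eta(t)\le\eta'(t)$.
\item[(iv)] Let $0<\delta<u$. If $U_0=0$ and $|U_i-ui^2/2|\le B+\delta i^2/2$ for all $i$, then
\[
\Lambda_0^{u+\delta}(t)-B\le\Lambda_0(t)\le\Lambda_0^{u-\delta}(t)+B .
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Otherwise, let $s>t_0$ be the first time at which the maximum is attained, at an interior site $i$. Since $F_i=\mathrm{const}-\Lambda_i+\Lambda'_i$, \eqref{eq:increase} gives $\eta_i'(s)=0$, so $\Delta F_i(s)\ge0$. The maximum therefore spreads to both neighbours, and eventually to $a$, a contradiction.

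For the other assertions we approximate the flow by elementary moves. A \emph{toppling} at $(j,s)$ changes one entry of a sequence $\tilde W$ according to
\[
\tilde W_j\ \longleftarrow\ \min\big(\tilde W_j,\ \tfrac12(\tilde W_{j-1}+\tilde W_{j+1}+\nabla Z_j(s))\big).
\]
In terms of $\tilde\Lambda=U-\tilde W$, it replaces $\tilde\Lambda_j$ by the larger of $\tilde\Lambda_j$ and $\xi_j(s)+\frac12(\tilde\Lambda_{j-1}+\tilde\Lambda_{j+1})$. Start from $\tilde W=U$. For $s=0,t/n,2t/n,\dots,t$ in turn, perform $n$ sweeps of topplings at time $s$ through the sites $|j|\le n$.

By~\eqref{eq:constraint}, the outcome satisfies $\tilde\Lambda\le\Lambda(t)$. By induction on $r$, after the $r$-th sweep at time $s$ and for $|j|+r\le n$, $\tilde\Lambda_j$ is at least the value of any strategy started at $j$ that has $\tau\le r$ and uses only grid times up to $s$. Proposition~\ref{prop:control} and the continuity of $Z$ then show that $\tilde W\to W(t)$ pointwise as $n\to\infty$.

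Apply the same topplings to both solutions. A toppling at $j$ replaces $F_j$ by a number lying between $F_j$ and $\frac12(F_{j-1}+F_{j+1})$. This does not increase $\sup_iF_i$, so $\sup_iF_i(t)\le\sup_iF_i(0)$. Comparing $W$ with $W^{u\pm\delta}$ gives (iv).

A toppling cannot create a dip either. Indeed, if a new dip uses the site $j$, then one of the old values at $j-1,j,j+1$ has the same strict sign as the new value at $j$. That site differs from the sites of opposite sign in the dip, so it can take the place of $j$. Having no dip is preserved under pointwise limits, which proves (ii). Finally, a sequence is concave if and only if adding an affine function never produces a dip. So (ii) implies (iii).
\end{proof}

The next lemma is the key deterministic step. It orders the gaps of two solutions that were not ordered initially, using only information on the integrated forces.

\begin{lem}[Ordering criterion]\label{lem:order}
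Let $A>0$ and $0<\delta<u$, and assume that
\begin{equation}\label{eq:almostflat}
|x_i(0)-x_0(0)-iu|\le A+\delta|i|/8\quad\text{for all }i\in\Z .
\end{equation}
Then, for every $T>0$,
\begin{align*}
\Lambda_0^{u+\delta/2}(T)-\Lambda_0^{u+\delta}(T)>6A^2/\delta\quad&\Longrightarrow\quad\eta_0(T)\le\eta_0^{u+\delta}(T),\\
\Lambda_0^{u-\delta}(T)-\Lambda_0^{u-\delta/2}(T)>6A^2/\delta\quad&\Longrightarrow\quad\eta_0(T)\ge\eta_0^{u-\delta}(T).
\end{align*}
\end{lem}

\begin{proof}
Put $b_i=x_i(0)-x_0(0)-iu$. Summing~\eqref{eq:almostflat}, we can choose $U$ with $U_0=0$ and
\[
|U_i-ui^2/2|\le A|i|+\delta i^2/8\le 2A^2/\delta+\delta i^2/4 .
\]
Under the first hypothesis, Lemma~\ref{lem:comparison}(iv) gives $D:=\Lambda_0(T)-\Lambda_0^{u+\delta}(T)>4A^2/\delta$.

Assume by contradiction that $\eta_0(T)>\eta_0^{u+\delta}(T)$, and let $F=W-W^{u+\delta}$. Then $\Delta F_0(T)>0$. After adding an affine function, we may assume that $F_{\pm1}(T)>0>F_0(T)$, with $F_0(T)$ so close to zero that
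\begin{equation}\label{eq:large}
F_0(0)=F_0(T)+D>4A^2/\delta .
\end{equation}
By Lemma~\ref{lem:comparison}(ii), $F(0)$ has a dip. Hence it has a local minimum $k$ with $F_k(0)<0$. The increments $p_i=F_i(0)-F_{i-1}(0)=b_i-\delta i+\mathrm{const}$ satisfy $p_k\le0\le p_{k+1}$. If $k\ge0$, then
\[
F_0(0)-F_k(0)\le\sum_{i=1}^k(p_{k+1}-p_i)\le\sum_{i=1}^k\Big(2A+\frac{\delta(k+1)}4-\delta(k+1-i)\Big)\le2Ak-\frac{\delta k^2}4 .
\]
If $k<0$, then
\[
F_0(0)-F_k(0)\le\sum_{i=k+1}^0(p_i-p_k)\le\sum_{i=k+1}^0\Big(2A+\frac{\delta|k|}4-\delta(i-k)\Big)\le2A|k|-\frac{\delta k^2}4 .
\]
Both bounds are at most $4A^2/\delta$, which contradicts~\eqref{eq:large}. The second implication follows in the same way with $F=W^{u-\delta}-W$.
\end{proof}

\subsection{Invariant measure}

Extend the stationary chains $\zeta_i$ to all $t\in\R$. Let $\eta^{u,t}$ denote the gaps at time $0$ of the solution started flat at time $-t$.

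\begin{prop}[Doeblin]\label{prop:doeblin}
The process $(\eta,\zeta)$ has a unique invariant measure $\pi_{N,u}$ and converges to it in total variation. Almost surely, $\eta^{u,t}$ is constant for large $t$, and its limit $\eta^{u,\infty}$ satisfies $(\eta^{u,\infty},\zeta(0))\sim\pi_{N,u}$.
\end{prop}

\begin{proof}
Suppose that $\sigma_1=\max v$ and $\sigma_2=\dots=\sigma_N=\min v$, and let $\bar\sigma$ be their mean. Then
\[
\sum_{i=1}^N(\sigma_i-\bar\sigma)x_i=-\sum_{i<N}c_i\eta_i,\qquad c_i=\sum_{j=1}^i(\sigma_j-\bar\sigma)>0 .
\]
By~\eqref{eq:basic}, this bounded quantity increases at rate $\sum_i(V_i-\bar\sigma)^2$. The rate takes finitely many values. It vanishes only if $\lambda_i=\lambda_N+c_i>0$ for all $1\le i<N$. So all configurations reach $\eta=(0,\dots,0,\ell)$ within a fixed time. From any state, the chains can reach such velocities and keep them for that long with positive probability. This is Doeblin's condition. The last assertion holds because such a period almost surely occurs in the past.
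\end{proof}

By shift invariance, $\E\,\eta_0^{u,t}=u$ for all $t\in[0,\infty]$.

\section{Equation of state}\label{sec:eos}

From now on, $u$ ranges over an arbitrary compact interval $J\subset(0,\infty)$. Constants $C,c>0$ may depend on the tumble mechanism, on $J$ and on small exponents $\eps$, but never on $N$ or on particle labels.

An event depending on a scale $T\ge1$ holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $Ce^{-T^c}$. This notion is stable under intersecting polynomially many events and under replacing $T$ by a power of $T$. We write $X\prec T^a$ if, for every $\eps>0$, $|X|\le T^{a+\eps}$ w.o.p.

Let $P_N(u)$ be the mean of $\lambda_0$ under $\pi_{N,u}$, and let $a_N(t,u)=\E\Lambda_0^u(t)$. By Proposition~\ref{prop:doeblin}, $a_N(t,u)/t\to P_N(u)$ as $t\to\infty$.

\begin{thm}[Equation of state]\label{thm:eos}
\begin{itemize}
\item[(i)] One has $\Lambda_0^u(t)-P_N(u)\,t\prec t^{3/4}$.
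\item[(ii)] The limit $P=\lim_{N\to\infty}P_N$ exists. It is convex and strictly decreasing. With constants depending only on the tumble mechanism,
\[
c\min(u^{-1},u^{-1/3})\le P(u)\le C\min(u^{-1},u^{-1/3})\quad\text{for all }u>0 .
\]
\end{itemize}
\end{thm}

The randomness of the tumbles is handled by a standard bounded differences inequality.

\begin{lem}\label{lem:azuma}
Let $t\ge1$ and suppose that $|f(\sigma)-f(\sigma')|\le\sum_{j=1}^N\gamma_j\int_0^t|\sigma_j-\sigma'_j|$. Then
\[
\PP(|f-\E f|\ge r)\le2\exp\Big(-\frac{cr^2}{t\sum_j\gamma_j^2}\Big).
\]
\end{lem}

\begin{proof}
Reveal the chains one after the other, each by its initial state and then by unit time intervals. Two copies of the chain can be coupled so that they merge in bounded mean time. Particle $j$ thus contributes at most $t+2$ martingale increments, each bounded by $C\gamma_j$. Azuma's inequality concludes.
\end{proof}

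As $Q$ is irreducible and $v$ is not constant, $\operatorname{Var}Z_j(t)\ge ct$ for $t\ge1$. Lemma~\ref{lem:azuma} and the Paley--Zygmund inequality then give, for deterministic coefficients $b_j$,
\begin{equation}\label{eq:PZ}
\PP\Big(\Big|\sum_{j=1}^Nb_jZ_j(t)\Big|\ge c\Big(t\sum_{j=1}^Nb_j^2\Big)^{1/2}\Big)\ge c .
\end{equation}

\subsection{Bounds on the pressure}

Let $\bar Z=\frac1N\sum_{i=1}^NZ_i$. For the flat start, let
\[
h_i(t)=x_i^u(t)-iu-\bar Z(t)
\]
be the displacement relative to the centre of mass. The upper bound below is a virial identity, of the kind used for the swim pressure in~\cite{Sol15}.

\begin{lem}\label{lem:pressure}
With constants depending only on the tumble mechanism,
\[
a_N(t,u)\le\frac{Ct}u,\qquad\frac c{1+u}\le P_N(u)\le\frac Cu,\qquad\liminf_{N\to\infty}P_N(u)\ge cu^{-1/3}\ \text{ for }u\le1 .
\]
Moreover, $P_N$ is convex and, with constants depending also on $J$,
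\begin{equation}\label{eq:slope}
c\,(u'-u)\le P_N(u)-P_N(u')\le C(u'-u)\quad\text{for }u<u'\text{ in }J .
\end{equation}
\end{lem}

\begin{proof}
\underline{Upper bound.} We have $\sum_ih_i=0$ and $\lambda_i\nabla h_i=\lambda_i(\eta_i-u)=-u\lambda_i$. Summation by parts gives
\begin{equation}\label{eq:virial}
\frac d{dt}\,\frac12\sum_{i=1}^Nh_i^2=\sum_{i=1}^Nh_i\sigma_i-u\sum_{i=1}^N\lambda_i .
\end{equation}
Let $g$ solve $-Qg=v$. Using shift invariance, Dynkin's formula and $|\dot h_0|\le2$,
\[
u\,a_N(t,u)\le\int_0^t\E[h_0\sigma_0]\,ds=\int_0^t\E[\dot h_0\,g(\zeta_0)]\,ds-\E[h_0(t)g(\zeta_0(t))]\le4\|g\|_\infty t .
\]

\underline{Lower bound.} Start from $\pi_{N,u}$, and let $t\ge1$ and $N\ge2n^2$. Consider the two strategies with $\tau=n^2$ in which all $t_k$ equal $t$, or all equal $0$. In~\eqref{eq:value} they have the same second term, whose mean is $-un^2/2$. The first term vanishes for the second strategy. For the first strategy it is $\sum_jb_jZ_j(t)$, where $b_j=-\Pw_0(S_{n^2}\ge j)$ for $j\ge1$ and $b_j=\Pw_0(S_{n^2}<j)$ for $j\le0$. This variable is centred and $\sum_jb_j^2\ge cn$. Taking the better strategy and using~\eqref{eq:PZ},
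\[
P_N(u)\,t=\E\Lambda_0(t)\ge c\sqrt{nt}-un^2/2 .
\]
The choice $n=1$, $t=C(1+u^2)$ gives $P_N(u)\ge c/(1+u)$. For small $u$, the choice $t=1$, $n=\lfloor(c/u)^{2/3}\rfloor$ gives $P_N(u)\ge cu^{-1/3}$ for large $N$.

\underline{Slope.} The function $P_N$ is convex as a limit of convex functions. Being between $0$ and $C/u$, it is uniformly Lipschitz on $J$. Let $b=\max J$ and choose $R>b$ with $C/R\le c/(2+2b)$. By convexity, the slopes of $P_N$ on $J$ are at most $(P_N(R)-P_N(b))/(R-b)$, which is negative uniformly in $N$.
\end{proof}

\subsection{Concentration of the integrated force}

Particles move at speed at most one. From the flat start, clusters at time $t$ therefore contain at most $1+2t/u$ particles, and~\eqref{eq:basic} gives the crude bound
\begin{equation}\label{eq:crude}
\Lambda_0^u(t)\le Ct^2\quad\text{for }t\ge1 .
\end{equation}

\begin{lem}\label{lem:concentration}
Let $t\ge1$.
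\begin{itemize}
\item[(i)] One has $\Lambda_0^u(t)-a_N(t,u)\prec t^{3/4}$.
\item[(ii)] For every $L\ge1$, $\Lambda_0^u(t)$ is within $Ct^3/\sqrt L$ of a function of $(\sigma_j)_{|j|\le L}$ that does not depend on $N$.
\end{itemize}
\end{lem}

\begin{proof}
For $M\ge1$, let $f_M$ be the supremum of the values of strategies with $\Ew_0\tau\le M$. The value of a strategy at spacing $u$ is its value at spacing $u/2$ minus $\frac u4\Ew_0\tau$. The strategy $\tau=0$ has value $0$. Therefore
\begin{equation}\label{eq:restrict}
M\ge\tfrac4u\,\Lambda_0^{u/2}(t)\quad\Longrightarrow\quad\Lambda_0^u(t)=f_M .
\end{equation}

(i) Fix a strategy with $\Ew_0\tau\le M$. We bound the coefficient of $\sigma_j(s)$ in $\Ew_0[Y_{S_{\tau(s)}}(s)]$, for $|j|\le N/2$. We have $\Ew_0S_{\tau(s)}^2\le M$. Chebyshev's inequality, summed over the periodic copies of $j\ne0$, bounds the coefficient by $CM/j^2$ in absolute value. Since $\Ew_0S_{\tau(s)}=0$, we may also replace $Y_k$ by $Y_k-\frac kN\sum_{i=1}^N\sigma_i$. This is periodic in $k$ and has coefficients in $[-1,1]$.

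So Lemma~\ref{lem:azuma} applies to $f_M$ with $\gamma_j=\min(1,CM/j^2)$. As $\sum_j\gamma_j^2\le C\sqrt M$,
\begin{equation}\label{eq:fM}
\PP(|f_M-\E f_M|\ge r)\le2\exp\big(-cr^2/(t\sqrt M)\big).
\end{equation}
We use this twice. By~\eqref{eq:crude}, the condition in~\eqref{eq:restrict} always holds for $M=Ct^2$. Then \eqref{eq:fM} and Lemma~\ref{lem:pressure} give $\Lambda_0^u(t)\prec t$. The same is true at spacing $u/2$, so $\Lambda_0^u(t)=f_M$ w.o.p.\ for $M=t^{1+\eps}$. Both variables lie in $[0,Ct^2]$, so their means differ by $O(1)$. A second use of~\eqref{eq:fM} proves (i).

(ii) It is enough to consider strategies with $\Ew_0\tau\le M=Ct^2$. Replacing $\tau$ by $\tau\wedge L$ can only increase the second term of~\eqref{eq:value}. Since $Y$ is $1$-Lipschitz, it changes the integrand by at most
\[
\Ew_0\big|S_{\tau(s)}-S_{\tau(s)\wedge L}\big|\le(\Ew_0\tau)^{1/2}\,\Pw_0(\tau>L)^{1/2}\le M/\sqrt L .
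\]
The supremum over strategies with $\tau\le L$ is thus the required function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eos}]
Fix $\eps\in(0,1/4)$ and let $t$ be large. By~\eqref{eq:W}, the configuration $x^u(t)$ admits the potential $ui^2/2+e_i$, where
\[
e_i=\Lambda_0^u(t)-\Lambda_i^u(t)+\sum_{j=1}^i\big(Z_j(t)-\bar Z(t)\big),
\]
with the usual convention for the sum when $i\le0$. Put $B=t^{3/4+\eps}$ and $\delta=t^{-1/4+\eps}$. We claim that w.o.p.\ $|e_i|\le B+\delta i^2/2$ for all $i$. For $|i|\le t^2$ this follows from Lemmas~\ref{lem:azuma} and~\ref{lem:concentration}, since $\sqrt{|i|t}\le t^{3/4}+t^{-1/4}i^2$. For $|i|>t^2$ it follows from $|e_i|\le Ct^2+2|i|t$.

Apply Lemma~\ref{lem:comparison}(iv) on the time interval $[t,2t]$ and take expectations. The velocities are stationary, and~\eqref{eq:crude} controls the exceptional event, so
\[
a_N(t,u+\delta)-B-C\le a_N(2t,u)-a_N(t,u)\le a_N(t,u-\delta)+B+C .
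\]
The function $a_N(t,\cdot)$ is convex and lies between $0$ and $Ct/u$, so it is $Ct$-Lipschitz near $J$. Hence $|a_N(2t,u)-2a_N(t,u)|\le Ct^{3/4+\eps}$. Summing over the times $2^kt$ gives
\begin{equation}\label{eq:mean}
|a_N(t,u)/t-P_N(u)|\le Ct^{-1/4+\eps}.
\end{equation}
Together with Lemma~\ref{lem:concentration}(i), this proves (i).

By Lemma~\ref{lem:concentration}(ii), $a_N(t,u)$ converges as $N\to\infty$ for each fixed $t$. By~\eqref{eq:mean}, so does $P_N(u)$. The rest of (ii) follows from Lemma~\ref{lem:pressure}, except for the bound $P(u)\le Cu^{-1/3}$. That bound is not used in the sequel and is proved in the appendix.
\end{proof}

\section{Absence of phase separation}\label{sec:nomips}

\begin{thm}[Homogeneity on all scales]\label{thm:nomips}
The following estimates are uniform in $N$ and $u\in J$.
\begin{itemize}
\item[(i)] Uniformly in $t\in[0,\infty]$, one has $\sum_{i=0}^{n-1}\eta_i^{u,t}-nu\prec n^{1/2}$.
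\item[(ii)] From the flat start, $h_0(t)\prec t^{1/4}$.
\item[(iii)] Let $\eps\in(0,1/4)$, let $T$ be large and set $\delta=T^{-1/4+\eps}$. Uniformly in $t\in[T,\infty]$, w.o.p.\ in $T$,
\begin{equation}\label{eq:sandwich}
\eta_0^{u-\delta,T}\le\eta_0^{u,t}\le\eta_0^{u+\delta,T}.
\end{equation}
\end{itemize}
\end{thm}

The case $t=\infty$ of (i) is the estimate of Theorem~\ref{thm:summary}(1). Assertion (ii) is the single-file bound for a tagged particle. We first combine the ordering criterion with the strict monotonicity of the pressure.

\begin{lem}\label{lem:sandwich}
Let $\eps\in(0,1/4)$. There is a constant $C_1$ with the following property. If $A>0$ and
\[
\max\big(T^{-1/4+\eps},\,C_1AT^{-1/2}\big)\le\delta\le u/2,
\]
then w.o.p.\ every solution satisfying~\eqref{eq:almostflat} obeys $\eta_0^{u-\delta}(T)\le\eta_0(T)\le\eta_0^{u+\delta}(T)$. The event depends only on the velocities.
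\end{lem}

\begin{proof}
By Theorem~\ref{thm:eos}(i) and~\eqref{eq:slope}, both force differences in Lemma~\ref{lem:order} are w.o.p.\ at least $c\delta T-2T^{3/4+\eps/2}$. For large $T$ this is at least $c\delta T/2$, which exceeds $6A^2/\delta$ if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nomips}]
For $\beta\in[1/4,1/2)$, consider the two statements
\[
(H_\beta):\ h_0(t)\prec t^\beta,\qquad\qquad(B_\beta):\ \sum_{i=0}^{n-1}\eta_i^{u,t}-nu\prec n^{2\beta}\ \text{ uniformly in }t\in[0,\infty].
\]
Each is understood to hold for every compact interval $J$. We improve $\beta$ by passing back and forth between them.

\underline{Step 1: $(H_{3/8})$ holds.} For $1\le n\le\sqrt t$, equation~\eqref{eq:integrated} and Lemmas~\ref{lem:azuma} and~\ref{lem:concentration} give
\begin{equation}\label{eq:average}
\sum_{j=1}^nh_j(t)=\sum_{j=1}^n\big(Z_j(t)-\bar Z(t)\big)+\Lambda_0^u(t)-\Lambda_n^u(t)\prec t^{3/4}.
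\end{equation}
The same holds for the sum over $-n\le j\le-1$. The particles are ordered, so $h_{-j}-nu\le h_0\le h_j+nu$ for $1\le j\le n$. Average over $j$ and take $n=\lfloor t^{3/8}\rfloor$.

\underline{Step 2: $(H_\beta)$ implies~\eqref{eq:sandwich} with $\delta=T^{\beta-1/2+\eps}$, for $0<\eps<1/2-\beta$.} First note that
\begin{equation}\label{eq:earlier}
h_i(r)\prec T^\beta\quad\text{uniformly in }r\in[0,T].
\end{equation}
This follows from $(H_\beta)$ if $r\ge T^\beta$, and from $|h_i(r)|\le2r$ otherwise.

Set $\delta_T=T^{\beta-1/2+\eps/2}$ and $A=T^{\beta+\eps/4}$. W.o.p.\ the configuration $x^u(r)$ satisfies~\eqref{eq:almostflat} with these parameters. Indeed, use~\eqref{eq:earlier} for $|i|\le T^2$, and $|h_i-h_0|\le4T$ for $|i|>T^2$. Lemma~\ref{lem:sandwich}, applied on the time interval $[-T,0]$, shows that w.o.p.
\begin{equation}\label{eq:onestep}
\eta_0^{u-\delta_T,T}\le\eta_0^{u,T+r}\le\eta_0^{u+\delta_T,T},\qquad\text{uniformly in }r\in[0,T].
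\end{equation}

Now let $2^kT\le t<2^{k+1}T$. Apply~\eqref{eq:onestep} successively at the scales $2^kT,2^{k-1}T,\dots,T$. The spacing changes in total by at most
\[
\sum_{j\ge0}\delta_{2^jT}\le C\delta_T\le\delta,
\]
so it stays in a fixed compact interval when $T$ is large. The total failure probability is at most $\sum_{j\ge0}Ce^{-(2^jT)^c}$. Neither bound depends on $k$. By Lemma~\ref{lem:comparison}(iii), $\eta^{w,T}$ is non-decreasing in $w$, and~\eqref{eq:sandwich} follows for finite $t$. The case $t=\infty$ follows from Proposition~\ref{prop:doeblin} and Fatou's lemma.

\underline{Step 3: $(H_\beta)$ implies $(B_\beta)$.} Take $T=n^2$. For $t\le T$, the quantity in $(B_\beta)$ has the law of $h_n(t)-h_0(t)$, so~\eqref{eq:earlier} applies. For $t>T$, sum the inequalities of Step~2 over the sites $0\le i<n$. The case $t=T$ shows that the two outer sums are $n(u\pm\delta)$ up to an error $\prec n^{2\beta}$. Finally, $n\delta=n^{2\beta+2\eps}$ and $\eps$ is arbitrarily small.

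\underline{Step 4: $(B_\beta)$ implies $(H_{\beta'})$ with $\beta'=3\beta/(2+4\beta)$.} Any block of at most $n$ gaps is the difference of two blocks of between $n$ and $2n$ gaps. So $(B_\beta)$ gives $\max_{1\le j\le n}|h_j(t)-h_0(t)|\prec n^{2\beta}$. Take $n=\lfloor t^{3/(4+8\beta)}\rfloor$, which is at most $\sqrt t$. Then $t^{3/4}/n$ and $n^{2\beta}$ are both of order $t^{\beta'}$, and~\eqref{eq:average} yields $(H_{\beta'})$.

\underline{Conclusion.} Starting from $3/8$, the iterates of $\beta\mapsto3\beta/(2+4\beta)$ decrease to $1/4$. So $(H_\beta)$ holds for $\beta$ arbitrarily close to $1/4$, which is the statement $(H_{1/4})$. This is (ii). Steps~2 and~3 with $\beta=1/4$ give (iii) and (i).
\end{proof}

\begin{cor}[Clusters and gaps]\label{cor:clusters}
One has $\pi_{N,u}(K_0\ge n)+\pi_{N,u}(\eta_0\ge n)\le Ce^{-n^c}$. In particular, $\max_iK_i$ and $\max_i\eta_i$ are at most $(\log N)^C$ with probability tending to one.
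\end{cor}

\begin{proof}
If $K_0\ge2n+1$, then $x_n=x_0$ or $x_{-n}=x_0$. Moreover, $\eta_0\le x_n-x_0$ for every $n\ge1$. Apply Theorem~\ref{thm:nomips}(i), and then a union bound.
\end{proof}

\begin{cor}[Thermodynamic limit]\label{cor:limit}
One has $\E|\eta_0^{u,\infty}-\eta_0^{u,T}|\le CT^{-1/4+\eps}$ for $T\ge1$. As $N\to\infty$, the finite-dimensional marginals of $\pi_{N,u}$ converge to those of a measure $\nu_u$ on $(\R_+\times\mathcal S)^\Z$. This measure has mean gap $u$, and it is invariant and mixing under shifts.
\end{cor}

\begin{proof}
W.o.p.\ both gaps lie in the interval~\eqref{eq:sandwich}, whose length is non-negative and has mean $2\delta$. Their second moments are uniformly bounded by Theorem~\ref{thm:nomips}(i), so the exceptional event is negligible. This proves the first claim.

Now build all the rings from one independent family $(\zeta_j)_{j\in\Z}$, the $N$-th ring using the labels $-N/2<j\le N/2$. By~\eqref{eq:integrated} and Lemma~\ref{lem:concentration}(ii), $\eta_i^{u,T}$ is within $CT^3/\sqrt L$ of a function of $(\zeta_j)_{|j-i|\le L+1}$ that depends on neither $N$ nor $i$. Choosing first $T$ and then $L$, we see that $\eta_i^{u,\infty}$ is Cauchy in $L^1$ as $N\to\infty$. The limit is a shift-equivariant function of an i.i.d.\ sequence, and is therefore mixing.
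\end{proof}

It remains to see that the exponent $1/2$ is the true one.

\begin{prop}[Optimality]\label{prop:optimal}
For every $\gamma\in(0,1)$ there is $n_0$ such that, under $\pi_{N,u}$,
\[
\E|x_n-x_0-nu|\ge cn^{(1-\gamma)/2}\quad\text{for }n_0\le n\le N/2 .
\]
\end{prop}

\begin{proof}
Start from $\pi_{N,u}$, and let $t=n^{2-\gamma}$. Write each block as a difference of two blocks of at least $\sqrt t$ gaps. Theorem~\ref{thm:nomips}(i) then shows that w.o.p.\ $|x_i(0)-x_0(0)-iu|\le C(|i|+\sqrt t)^{1/2+\eps}$ for all $i$. So Lemma~\ref{lem:comparison}(iv) applies with $B=Ct^{3/4+\eps}$ and $\delta=Ct^{-1/4+\eps}$. By Theorem~\ref{thm:eos}(i) and~\eqref{eq:slope}, $\Lambda_i(t)-P_N(u)t\prec t^{3/4}$ for each $i$.

Let $R=\frac1n\sum_{j=1}^n(x_j-x_{j-n})$. By~\eqref{eq:integrated},
\[
R(t)-R(0)=\frac1n\sum_{j=1}^n(Z_j-Z_{j-n})(t)+\frac1n(2\Lambda_0-\Lambda_n-\Lambda_{-n})(t).
\]
By~\eqref{eq:PZ}, the first term exceeds $cn^{(1-\gamma)/2}$ in absolute value with probability at least $c$. The second term is $\prec n^{1/2-3\gamma/4}$, hence negligible. Stationarity and shift invariance give $\E|R(t)-R(0)|\le2\E|x_n-x_0-nu|$, and the result follows.
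\end{proof}

\section{From microscopic to macroscopic dynamics}\label{sec:hydro}

Fix $u>0$, and define on the torus $\mathbb T=\R/u\Z$ the empirical measure
\[
\mu_t^N=\frac1N\sum_{i=1}^N\delta_{x_i(N^2t)/N}.
\]
Set $\Pi(\rho)=P(1/\rho)$ and $\Pi(0)=0$. By Theorem~\ref{thm:eos}, $\Pi$ is an increasing homeomorphism of $[0,\infty)$. A \emph{solution} of
\begin{equation}\label{eq:pde}
\partial_t\rho=\partial_y^2\,\Pi(\rho)
\end{equation}
is a weakly continuous curve $(\mu_t)_{t\ge0}$ of probability measures on $\mathbb T$, which for $t>0$ has a density $\rho$ that is locally bounded on $(0,\infty)\times\mathbb T$ and satisfies~\eqref{eq:pde} in the sense of distributions.

\begin{thm}[Hydrodynamic limit]\label{thm:hydro}
For every probability measure $\mu_0$ on $\mathbb T$, equation~\eqref{eq:pde} has a unique solution starting from $\mu_0$. It satisfies $\sup_y|\Pi(\rho(t,y))-\Pi(1/u)|\le C/t$. Consider any deterministic initial positions and internal states such that $\mu_0^N\to\mu_0$ weakly. Then, for every $T>0$ and every continuous $\varphi$,
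\[
\sup_{t\le T}\Big|\int\varphi\,d\mu_t^N-\int\varphi\,d\mu_t\Big|\longrightarrow0\quad\text{in probability}.
\]
\end{thm}

The initial measure may contain macroscopic clusters and empty regions. The proof works with the potential $W$, for which the dynamics is a monotone scheme in the sense of Barles and Souganidis~\cite{BS91}. Its consistency on parabolas is the estimate
\begin{equation}\label{eq:consistent}
\theta_N:=\sup_{w\in J,\ t\le T,\ i\in\Z}\big|N^{-2}\Lambda_i^w(N^2t)-P(w)t\big|\longrightarrow0\quad\text{in probability}.
\end{equation}
For finitely many $w$ and $t$, this follows from Theorem~\ref{thm:eos} and a union bound over $i$. It extends to all $w$ and $t$ because $\Lambda_i^w(t)$ is monotone in each of them and $P$ is continuous.

\begin{proof}[Proof of Theorem~\ref{thm:hydro}]
\underline{Step 1: uniqueness.} Let $\|\cdot\|_{-1}$ be the $H^{-1}$ norm on distributions of zero mean. For two solutions and $t>0$,
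\[
\frac d{dt}\,\frac12\|\rho-\rho'\|_{-1}^2=-\int(\rho-\rho')\big(\Pi(\rho)-\Pi(\rho')\big)\,dy\le0 .
\]
On the torus, weak convergence of probability measures implies convergence in $H^{-1}$. Two solutions with the same initial measure thus coincide.

\underline{Step 2: rescaled potentials.} Label the particles starting from a point that is not an atom of $\mu_0$. Then $m\mapsto x_{\lceil Nm\rceil}(0)/N$ converges in $L^1_{\rm loc}$ to a non-decreasing function $X_0$. It satisfies $X_0(m+1)=X_0(m)+u$ and maps Lebesgue measure on $[0,1]$ to $\mu_0$. Set $\W_0(m)=\int_0^mX_0$.

Couple each $\zeta_i$ with a stationary copy. With probability tending to one, all pairs have merged by time $(\log N)^2$, and no particle has moved by more than that amount. Restarting at this time, we may assume that the velocities are stationary. The initial positions then depend on the velocities, but this is harmless, since all the probabilistic estimates below concern the velocities alone.

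For $m\in\Z/N$, put $\W^N(t,m)=N^{-2}W_{Nm}(N^2t)$, with $U_0=0$. After translating all particles by $o(N)$, the difference $\W^N(t,\cdot)-\W_0$ is $1$-periodic. At $t=0$ it tends to zero uniformly.

Choose smooth functions $\W_0^k\to\W_0$ uniformly, with $\W_0^k-\W_0$ periodic and $\partial_m^2\W_0^k>0$. For instance, mollify $\W_0$ with an even kernel and take a convex combination with a parabola. Choose a smooth $P_k$ with $P_k'<0$ and $|P_k-P|\le1/k$ on the range $J_k$ of $\partial_m^2\W_0^k$. The periodic problem $\partial_tw=-\partial_m^2P_k(w)$, $w(0)=\partial_m^2\W_0^k$, is quasilinear and uniformly parabolic with smooth data. It therefore has a global smooth solution with values in $J_k$~\cite[Chapter V]{LSU68}. Then $\W^k(t)=\W_0^k-\int_0^tP_k(w)$ solves
\[
\partial_t\W^k=-P_k(\partial_m^2\W^k).
\]

\underline{Step 3: comparison.} We claim that, for fixed $k$ and $\gamma>0$, with probability tending to one,
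\begin{equation}\label{eq:claim}
\sup_{t\le T,\,m}|\W^N-\W^k|\le\sup_m|\W^N(0,m)-\W_0^k(m)|+(1/k+\gamma)T+\gamma .
\end{equation}
We bound $\W^N-\W^k$ from above; the other bound is symmetric. Let $\Phi=\W^k+(1/k+\gamma)t$. Let $M$ be the maximum of $\W^N-\Phi$, attained at $(t_*,m_*)$. Suppose that $M$ exceeds the maximum at time $0$ by more than $\gamma$.

Choose $\delta>0$ with $|P(w+\delta)-P(w)|\le\gamma/2$ on $J_k$, and set $w_*=\partial_m^2\W^k(t_*,m_*)+\delta$. Define
\[
\psi(t,m)=\W^N(t_*,m_*)+\partial_m\Phi(t_*,m_*)(m-m_*)+\tfrac12w_*(m-m_*)^2+P(w_*)(t_*-t).
\]
By Taylor's formula, there is $r>0$, independent of $N$ and of $(t_*,m_*)$, such that
\[
\psi\ge\Phi+M+\tfrac\delta4(m-m_*)^2+\tfrac\gamma4(t_*-t)\quad\text{for }|m-m_*|\le r,\quad\max(0,t_*-r)\le t\le t_* .
\]
Hence $\W^N\le\psi-\kappa$ on the sides and the bottom of this box, for some $\kappa>0$ independent of $N$. If the bottom is at $t=0$, we use here the assumption on $M$.

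By~\eqref{eq:consistent}, $\psi$ is within $\theta_N$ of the rescaled flat solution $W^{w_*}$, with a suitable affine function added. Lemma~\ref{lem:comparison}(i) gives $\W^N(t_*,m_*)\le\psi(t_*,m_*)-\kappa+2\theta_N$. This is false as soon as $2\theta_N<\kappa$, which proves~\eqref{eq:claim}.

\underline{Step 4: convergence.} By~\eqref{eq:claim}, the sequence $\W^k$ is uniformly Cauchy on $[0,T]\times\R$. Its limit $\W$ is continuous and convex in $m$, and $\W^N\to\W$ uniformly in probability.

By~\eqref{eq:W}, the convex function $m\mapsto N^{-2}\sum_{j=1}^{Nm}x_j(N^2t)$ differs from $\W^N(t,m)$ by $N^{-2}\sum_{j=1}^{Nm}Z_j(N^2t)$ and by the term $-N^{-2}\Lambda_0(N^2t)$, which does not depend on $m$. The former tends to zero uniformly for $|m|\le2$ and $t\le T$, by Lemma~\ref{lem:azuma} and a union bound over $m$ and integer microscopic times. Uniform convergence of convex functions implies local $L^1$ convergence of their derivatives. Hence, in probability,
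\begin{equation}\label{eq:lagrange}
\sup_{t\le T}\int_0^1\big|x_{\lceil Nm\rceil}(N^2t)/N-\partial_m\W(t,m)\big|\,dm\longrightarrow0 .
\end{equation}
So $\mu_t^N$ converges, uniformly in $t\le T$, to the image $\mu_t$ of Lebesgue measure on $[0,1]$ under $\partial_m\W(t,\cdot)$. For the same reason, $\mu_t$ is weakly continuous in $t$ and is the limit of the analogous images $\mu_t^k$ under $X^k=\partial_m\W^k$.

\underline{Step 5: identification of the limit.} The measure $\mu_t^k$ has the smooth density $\rho^k(t,X^k)=1/\partial_mX^k$. Set $\Pi_k(\rho)=P_k(1/\rho)$. For smooth $\varphi$, integration by parts gives
\[
\frac d{dt}\int_0^1\varphi(X^k)\,dm=\int_0^1\varphi''(X^k)\,\partial_mX^k\,P_k(\partial_mX^k)\,dm=\int_{\mathbb T}\varphi''\,\Pi_k(\rho^k)\,dy .
\]
That is, $\partial_t\rho^k=\partial_y^2\Pi_k(\rho^k)$.

We now use the classical smoothing estimate for gradient flows~\cite[Theorem 3.2]{Bre73}, whose proof is short in this setting. The quantity $I=\|\partial_t\rho^k\|_{-1}^2=\int|\partial_y\Pi_k(\rho^k)|^2$ is non-increasing, because the flow contracts $H^{-1}$. Let $j'=\Pi_k$ and $\mathcal E=\int(j(\rho^k)-j(1/u))\,dy\ge0$. Then $\mathcal E'=-I$, and by convexity $\mathcal E\le-\frac12\frac d{dt}\|\rho^k-1/u\|_{-1}^2$. Therefore
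\[
\tfrac12t^2I(t)\le\int_0^tsI(s)\,ds\le\int_0^t\mathcal E(s)\,ds\le\tfrac12\|\rho^k(0)-1/u\|_{-1}^2\le C .
\]
The density $\rho^k(t,\cdot)$ takes the value $1/u$ somewhere. So the functions $\Pi_k(\rho^k(t,\cdot))$ are equicontinuous and within $C/t$ of $\Pi_k(1/u)$. They are also within $1/k$ of $\Pi(\rho^k(t,\cdot))$, and $\Pi^{-1}$ is continuous on $[0,\infty)$. Hence $\rho^k(t,\cdot)$ converges uniformly to a density of $\mu_t$, which obeys the stated bound. Dominated convergence yields~\eqref{eq:pde}.
\end{proof}

\section{Mixing time}\label{sec:mixing}

Let $d_N$ be the Wasserstein distance between laws of $(\eta,\zeta)$ associated with the cost
\[
\frac1N\sum_{i=1}^N\Big(\frac{|\eta_i-\eta_i'|}u+1_{\{\zeta_i\ne\zeta_i'\}}\Big),
\]
which is at most $3$. Let $t_\mix(\eps)$ be the infimum of the times at which the law of the process is within $d_N$-distance $\eps$ of $\pi_{N,u}$ for every initial state. We make no claim about the total variation distance, which is the one used for a pair in~\cite{GHM25}.

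\begin{thm}[Mixing time]\label{thm:mixing}
For every $u>0$ and $\eps\in(0,1)$ there are $C(\eps),C'(\eps)>0$ such that, for all large $N$,
\[
C(\eps)N^2\le t_\mix(\eps)\le C'(\eps)N^2 .
\]
\end{thm}

\subsection{Lower bound}

The slow observable is the spread of a single large cluster.

\begin{proof}[Proof of the lower bound]
Start from $x_1=\dots=x_N=0$. Let $\gamma=(1-\eps)/4$ and $k=\lceil\gamma N\rceil$. The observable $G=(x_{N-k}-x_k)/\ell\in[0,1]$ is $1$-Lipschitz for the cost. Its stationary mean is $1-2\gamma+o(1)$.

Here $\partial_m\W(t,\cdot)\to0$ in $L^1(0,1)$ as $t\to0$. By~\eqref{eq:lagrange} and the ordering of the particles, there is $t_0>0$ such that, with probability tending to one, $G\le\gamma$ up to time $t_0N^2$. At all these times the distance to $\pi_{N,u}$ is at least $1-3\gamma-o(1)>\eps$.
\end{proof}

\subsection{Upper bound}

The upper bound comes from squeezing every solution between the same two flat solutions.

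\begin{proof}[Proof of the upper bound]
Couple the process with a stationary copy so that all internal states agree from time $t/2$ on. This can be done with failure probability at most $CNe^{-ct}$.

Every configuration satisfies~\eqref{eq:almostflat} with $A=Nu$. Set $\delta=C_1Nu\sqrt{2/t}+t^{-1/5}$, which is at most $u/2$ when $t\ge CN^2$. Apply Lemma~\ref{lem:sandwich} on the time interval $[t/2,t]$ at each of the $N\le\sqrt t$ sites. W.o.p.\ the gaps of both copies at time $t$ lie between those of the two solutions started flat at time $t/2$ with spacings $u\pm\delta$.

The gaps of these two solutions sum to $N(u\pm\delta)$, so the cost is then at most $2\delta/u$. Hence the distance to $\pi_{N,u}$ is at most $C(Nt^{-1/2}+t^{-1/5})$ for all $t\ge CN^2$, and the result follows.
\end{proof}

\appendix

\section{Pressure and cluster size in the persistent regime}

This appendix completes the proof of Theorem~\ref{thm:eos}(ii) and shows that clusters do grow with the persistence. All expectations are under $\pi_{N,u}$, and constants depend only on the tumble mechanism.

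\begin{prop}\label{prop:persistent}
For $u\le1$ and $N$ large enough, $P_N(u)\le Cu^{-1/3}$ and $\E K_0\ge cu^{-2/3}$.
\end{prop}

\begin{proof}
\underline{Pressure.} Let $h$ be the periodic sequence with zero sum and $\nabla h=\eta-u$. Then $\dot h_i=V_i-\bar\sigma$, where $\bar\sigma=\frac1N\sum_i\sigma_i$. Set $\vartheta^2=\E(V_0-\bar\sigma)^2$. By stationarity, \eqref{eq:virial}, \eqref{eq:basic} and Dynkin's formula,
\begin{equation}\label{eq:twoid}
uP_N(u)=\E[h_0\,v(\zeta_0)],\qquad\vartheta^2=\E[\dot h_0\,v(\zeta_0)]=\E[h_0\,(-Qv)(\zeta_0)] .
\end{equation}
Let $\mathcal Q$ be the generator of $(\zeta_1,\dots,\zeta_N)$. The Poincar\'e inequality tensorizes, so the inverse of $-\mathcal Q$ on centred functions is bounded in $L^2$ uniformly in $N$. For every centred function $G$ of the internal states,
\begin{equation}\label{eq:response}
\E[h_0G]=\E\big[\dot h_0\,(-\mathcal Q)^{-1}G\big]\le C\vartheta\|G\|_2 .
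\end{equation}

Let $f$ be $v$ or $-Qv$, write $f_i=f(\zeta_i)$, and let $n\le N/4$. Define
\[
y_i=-\sum_{k=1}^{n-1}\Big(1-\frac kn\Big)f_{i+k},\qquad R_i=\max_{|j-i|\le n}|y_j|,\qquad q_i=y_i+\frac1n\sum_{k=0}^{n-1}R_{i+k}\ge0 .
\]
Each $y_i$ is an average of partial sums of independent centred variables. Doob's inequality thus gives $\|R_0\|_2\le C\sqrt n$. A direct computation shows that
\[
f_0=q_0-q_{-1}+G,\qquad G=\frac1n\sum_{k=0}^{n-1}f_k-\frac{R_{n-1}-R_{-1}}n .
\]
The function $G$ is centred and $\|G\|_2\le C/\sqrt n$. By shift invariance,
\[
\E[h_0(q_0-q_{-1})]=\E[(u-\eta_0)q_0]\le u\,\E q_0\le Cu\sqrt n .
\]
Together with~\eqref{eq:response}, this gives $\E[h_0f_0]\le C(u\sqrt n+\vartheta/\sqrt n)$. Take $n=\lceil u^{-2/3}\rceil$. The second identity in~\eqref{eq:twoid} yields $\vartheta^2\le C(u^{2/3}+\vartheta u^{1/3})$, so $\vartheta\le Cu^{1/3}$. The first identity then yields $uP_N(u)\le Cu^{2/3}$.

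\underline{Cluster size.} Suppose that $\lambda_0>0$, and let $\{l,\dots,r\}$ be the block of particles joined by positive forces that contains $0$ and $1$. It moves at the mean of its self-propulsions, so
\[
\lambda_0=\sum_{j=l}^0(\sigma_j-V_0)\le\Big|\sum_{j=l}^0\sigma_j\Big|+\Big|\sum_{j=1}^r\sigma_j\Big| .
\]
Let $\theta>0$. By Hoeffding's lemma, $\exp\big(2\theta(\pm\sum_{j=1}^k\sigma_j-\theta k)\big)$ is a supermartingale in $k\le N$. Hence $\max_{0\le k\le N}\big(|\sum_{j=1}^k\sigma_j|-\theta k\big)$ has mean at most $1/\theta$, and likewise to the left of $0$. Since $r-l+1\le K_0$, we obtain
\[
P_N(u)\le\theta\,\E K_0+2/\theta .
\]
Optimizing over $\theta$ gives $\E K_0\ge P_N(u)^2/8$, and Lemma~\ref{lem:pressure} concludes.
\end{proof}

\end{document}
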